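\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fc}{\hat f}
\newcommand{\tc}{\hat\theta}
\newcommand{\nm}[1]{\Vert#1\Vert}
\newcommand{\nl}[1]{\Vert#1\Vert_{\mathcal{L}_1}}
\newcommand{\ps}[2]{\langle#1,#2\rangle}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\tr}{tr}

\title{An Exact $\ell_1$-Oracle Inequality for the Lasso}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Massart and Meynet showed that the risk of the Lasso is at most a constant
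times the criterion of the deterministic Lasso, up to a remainder, once the
regularization parameter is large enough. We give the exact form of this
inequality. For every normalized dictionary of size $p$, every target and every
value of the parameter, the risk is at most the deterministic criterion plus
the risk of soft-thresholding pure noise in dimension $p$. None of the three
terms of this bound can be reduced, and the same comparison holds for
exponential moments.

As consequences, the best constant in the risk bound of Massart and Meynet is
$2+\sqrt2$, one weighted Lasso handles infinite dictionaries with leading
constant one, and the Lasso attains the Donoho--Johnstone minimax constant over
$\ell_1$-balls for all dictionaries.

These results rest on one Gaussian inequality: the mean squared distance from a
standard Gaussian vector to a symmetric convex set is subadditive under
intersection. Its exponential version has Royen's correlation inequality as a
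limiting case.

\medskip\noindent\textbf{Key-words:} Lasso, $\ell_1$-oracle inequalities,
soft-thresholding, $\ell_1$-balls, Gaussian correlation inequality.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

An element $f$ of a Hilbert space is observed in Gaussian noise of level
$\eps$, and we wish to estimate it by a linear combination of given vectors
$\phi_1,\dots,\phi_p$ of norm at most one. The basic example is the fixed design
regression model $Y_i=f(x_i)+\sigma\xi_i$, $1\le i\le n$, with the empirical
norm and $\eps=\sigma/\sqrt n$. There the Lasso of Tibshirani \cite{Tib} is
\[
\fc=\argmin_h\ \nm{Y-h}^2+\lambda\nl h ,
\]
where $h$ ranges over the span of the dictionary and $\nl h$ is the smallest
$\ell_1$-norm of a vector of coefficients of $h$. With no assumption on $f$ or
on the correlations between the $\phi_j$, a natural benchmark is the value of
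the same problem without noise,
\[
L(f,\lambda)=\inf_h\left(\nm{f-h}^2+\lambda\nl h\right).
\]
Massart and Meynet \cite[Theorem 3.2]{MM} proved that, for
$\lambda\ge4\eps(\sqrt{\ln p}+1)$ and some absolute constant $C$,
\begin{equation}\label{MM}
\E\left[\nm{f-\fc}^2+\lambda\nl\fc\right]\le C\left[L(f,\lambda)+\lambda\eps\right].
\end{equation}
A bound of this type for a truncated Lasso had been given in \cite{HCB}.

\medskip
Other work has sharpened \eqref{MM} in several directions. Rigollet and Tsybakov
\cite{RT}, Koltchinskii, Lounici and Tsybakov \cite{KLT}, and Sun and Zhang
\cite{SZ} obtain the constant one in front of the approximation term. Their
bounds give $\nm{f-\fc}^2\le L(f,2\lambda)$ on an event on which $\lambda/2$
dominates the $p$ correlations between the noise and the dictionary. In general
this requires $\lambda\ge(2+o(1))\eps\sqrt{2\ln p}$. Bellec and Tsybakov
\cite{BT} showed how concentration makes $\lambda$ independent of the confidence
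level. Smaller parameters have been studied for highly correlated dictionaries
\cite{vdGL,HL,DHL}, and for sparse targets under conditions of restricted
eigenvalue type \cite{BLT,B18}. Finally, Bellec \cite{B17} proved that least
squares constrained to an $\ell_1$-ball of radius $R$ attain the minimax order
$R\eps\sqrt{\ln(p\eps/R)}$ for every dictionary, up to a large numerical factor.

\medskip
Our main result, Theorem \ref{main}, removes both the condition on $\lambda$ and
the loss in the constants. It states that for \emph{every} $\lambda>0$,
\begin{equation}\label{intro}
\E\nm{f-\fc}^2\le L(f,\lambda)+p\,\E\left(\eps|Z|-\lambda/2\right)_+^2,
\qquad Z\sim\mathcal N(0,1).
\end{equation}
Equality holds when the dictionary is orthonormal and $f=0$, and neither term of
$L(f,\lambda)$ can be multiplied by a constant less than one. The theorem also
bounds exponential moments, again with a case of equality, and it allows an
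$\ell_1$-term on the left-hand side. This lets us compute the best constant in
\eqref{MM}.

We then turn to infinite dictionaries, where a single weighted Lasso improves on
the risk bound for the selected Lasso of \cite{MM}, and to $\ell_1$-balls, where
the Lasso has asymptotic risk at most $R\eps\sqrt{2\ln(p\eps/R)}$ for every
dictionary. This is the minimax risk found by Donoho and Johnstone \cite{DJ} in
the orthonormal case, constant included.

The proofs reduce the problem to the distance between a Gaussian vector and an
intersection of $p$ slabs. The main step is to show that orthogonal slabs are
the worst case. We deduce this from an inequality for general symmetric convex
sets, which appears to be new.

\medskip
Section \ref{s2} fixes the notation. Section \ref{s3} contains the oracle
inequality for finite dictionaries and its optimality. Infinite dictionaries are
treated in Section \ref{s4} and rates of convergence in Section \ref{s5}. The
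Gaussian inequality is stated in Section \ref{s6}, and all proofs are given in
Section \ref{s7}.

\section{Models and notations}\label{s2}

\subsection{General framework}

We use the framework of \cite{MM}. Let $\HH$ be a separable Hilbert space and
$W$ an isonormal process on $\HH$, that is, a centered Gaussian process with
$\E[W(g)W(h)]=\ps gh$. The observation is
\[
Y(h)=\ps fh+\eps W(h),\qquad h\in\HH,
\]
where $\eps>0$ is known. This covers fixed design regression and the white noise
model. The least squares criterion is $\gamma(h)=-2Y(h)+\nm h^2$.

A dictionary $\{\phi_j\}$ is \emph{normalized} if $\nm{\phi_j}\le1$ for all $j$.
We write $\theta.\phi=\sum_j\theta_j\phi_j$ and
$\nl h=\inf\{\nm\theta_1:h=\theta.\phi\}$. In statements of optimality, $\HH$ is
taken to be infinite dimensional.

\subsection{Soft-thresholding of pure noise}

Throughout, $Z$ is a standard normal variable. For $t\ge0$ and $0<s\le1$, set
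\[
\psi_0(t)=\E(|Z|-t)_+^2,\qquad
\psi_s(t)=\frac2s\ln\E\exp\left(\frac s2(|Z|-t)_+^2\right).
\]
The quantity $\psi_s(t)$ is nonincreasing in $t$. For $t>0$ it is continuous and
nondecreasing in $s\in[0,1]$, and
\begin{equation}\label{psi}
\psi_0(t)\le e^{-t^2/2},\qquad
\psi_0(t)\le\psi_1(t)\le\sqrt{8/\pi}\;t^{-3}e^{-t^2/2}.
\end{equation}
Indeed, if $g$ is the density of $Z$, then
$\psi_0(t)=2e^{-t^2/2}\int_0^\infty u^2e^{-tu}g(u)\,du$, while
\[
e^{\psi_1(t)/2}-1=2g(t)\int_0^\infty e^{-tu}(1-e^{-u^2/2})\,du\le2g(t)\,t^{-3}.
\]

\section{The Lasso for finite dictionaries}\label{s3}

\subsection{Definition of the estimator}

Let $\{\phi_1,\dots,\phi_p\}$ be a dictionary and $E$ its linear span. For
$\lambda>0$, the Lasso and its benchmark are
\[
\fc=\argmin_{h\in E}\ \gamma(h)+\lambda\nl h,\qquad
L(f,\lambda)=\min_{h\in E}\left(\nm{f-h}^2+\lambda\nl h\right).
\]
The criterion is strictly convex in $h$, so $\fc$ is unique.

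\subsection{The $\ell_1$-oracle inequality}

\begin{theorem}\label{main}
Assume that the dictionary is normalized. Let $f\in\HH$ and $0<\mu\le\lambda$,
and set $t=\mu/(2\eps)$ and
\[
\Delta=\nm{f-\fc}^2+(\lambda-\mu)\nl\fc-L(f,\lambda).
\]
Then, for all $0<s\le1$,
\begin{equation}\label{exp}
\E\exp\left(\frac{s\Delta}{2\eps^2}\right)\le\exp\left(\frac s2\,p\,\psi_s(t)\right).
\end{equation}
In particular, for all $z>0$, with probability at least $1-e^{-z}$,
\begin{equation}\label{dev}
\nm{f-\fc}^2+(\lambda-\mu)\nl\fc\le L(f,\lambda)+\eps^2\left(p\,\psi_1(t)+2z\right),
\end{equation}
and
\begin{equation}\label{mean}
\E\left[\nm{f-\fc}^2+(\lambda-\mu)\nl\fc\right]\le L(f,\lambda)+\eps^2p\,\psi_0(t).
\end{equation}
\end{theorem}

The number $\mu$ does not enter the estimator. It is the part of the penalty
that the analysis spends on the noise, and $\mu=\lambda$ gives \eqref{intro}.

\begin{remark}\
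\begin{enumerate}
\item Take $p\ge2$ and $\lambda=\mu=2\eps\sqrt{2\ln p}$. By \eqref{psi}, the
remainder in \eqref{mean} is at most $\eps^2(\ln p)^{-3/2}$, whereas that of
\eqref{MM} has order $\eps^2\sqrt{\ln p}$. Compared with \cite{RT,KLT,SZ},
inequality \eqref{dev} halves the coefficient of $\nl h$, and it remains valid
when the event used in those papers has negligible probability.
\item The Heaviside neurons on $\R^d$ considered in \cite[Section 6]{MM} define
at most $(n+1)^{d+1}$ distinct vectors on $n$ design points. Theorem \ref{main}
therefore applies to neural networks with $p=(n+1)^{d+1}$.
\item The proof bounds $\Delta$ by a convex function of the noise, see
\eqref{path2}. In the regression model, the theorem thus holds for any error
vector dominated by $\mathcal N(0,\sigma^2I)$ in the convex order. Examples are
centered Gaussian errors with covariance at most $\sigma^2I$, and independent
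centered errors bounded by $\sigma\sqrt{2/\pi}$.
\end{enumerate}
\end{remark}

\subsection{Optimality}

\begin{proposition}\label{sharp}
Fix $p\ge1$, $\eps>0$ and $\lambda>0$.
\begin{enumerate}
\item[(i)] If the dictionary is orthonormal, $f=0$ and $\mu=\lambda$, then
\eqref{exp} and \eqref{mean} are equalities.
\item[(ii)] If either of the two terms in the definition of $L(f,\lambda)$ is
multiplied by a constant $a\in[0,1)$, then \eqref{intro} fails for some
normalized dictionary and some $f$, whatever finite remainder
$r(p,\lambda,\eps)$ is used.
\item[(iii)] For each $\mu\in(0,\lambda]$, the supremum of $\E\Delta$ over $f$
and over normalized dictionaries of size $p$ is at least
$\frac12\eps^2p\,\psi_0(\mu/(2\eps))$.
\end{enumerate}
\end{proposition}

So the remainder is exact for the quadratic risk itself. When $\mu<\lambda$ we
determine it only up to a factor two. This is enough to find the smallest
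constant $C^*(p,\lambda/\eps)$ for which \eqref{MM} holds for all $f$ and all
normalized dictionaries of size $p$.

\begin{theorem}\label{const}
If $p\to\infty$ and $2\eps\sqrt{2\ln p}/\lambda\to\kappa\in(0,\infty)$, then
\[
C^*(p,\lambda/\eps)\longrightarrow
\begin{cases}1/(1-\kappa)&\text{if }\kappa<1,\\ \infty&\text{if }\kappa\ge1.\end{cases}
\]
Moreover, the smallest $C$ for which \eqref{MM} holds for all $p$ and all
$\lambda\ge4\eps(\sqrt{\ln p}+1)$ is $2+\sqrt2$.
\end{theorem}

Thus a lower bound on $\lambda$ is needed in \eqref{MM} because of the term
$\lambda\nl\fc$ on its left-hand side.

\subsection{A complement for sparse targets}

The inequalities of \cite{SZ,DHL} combine an $\ell_1$-term and a sparsity term.
Our argument gives a bound of this kind too. For $S\subset\{1,\dots,p\}$ and
$\eta\in[0,1]$, let $B(S,\eta)\in[0,\infty]$ be the smallest $B$ such that
\[
\nm{\delta_S}_1-\eta\nm{\delta_{S^c}}_1\le B\,\nm{\delta.\phi}
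\quad\text{for all }\delta\in\R^p .
\]
Here $\delta_S$ is the restriction of $\delta$ to $S$. The ratio
$|S|/B(S,\eta)^2$ is the compatibility factor of \cite{DHL} with cone parameter
$1/\eta$.

\begin{proposition}\label{sparse}
For a normalized dictionary and all $f$, $\lambda>0$, $\theta\in\R^p$, $S$ and
$\eta$,
\begin{multline*}
\E\nm{f-\fc}^2\le\nm{f-\theta.\phi}^2+(1+\eta)\lambda\nm{\theta_{S^c}}_1
+\frac{\lambda^2}4B(S,\eta)^2\\
+\eps^2|S|+\eps^2(p-|S|)\,\psi_0\left(\frac{(1-\eta)\lambda}{2\eps}\right).
\end{multline*}
\end{proposition}

The choice $S=\emptyset$, $\eta=0$ gives back \eqref{intro}.

\section{A weighted Lasso for infinite countable dictionaries}\label{s4}

For an ordered dictionary $\{\phi_j\}_{j\ge1}$, Massart and Meynet compute a
Lasso at each dyadic level of truncation and select a level by a second penalty.
The selection step can be replaced by weights that grow with the index, a
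familiar device in model selection \cite{BM}.

\subsection{Definition of the estimator}

Set $t_j=\sqrt{2\ln(j+1)}$. For $p\ge1$, let $\fc_p=\tc.\phi$, where $\tc$
minimizes
\[
\gamma(\theta.\phi)+2\eps\sum_{j\le p}t_j|\theta_j|
\]
over $\R^p$. Our estimator $\fc_\infty$ is the limit of $\fc_p$ as $p\to\infty$.
Its benchmark is
\[
L_\infty(f)=\inf_\theta\Big(\nm{f-\theta.\phi}^2+2\eps\sum_jt_j|\theta_j|\Big),
\]
the infimum being over finitely supported sequences.

\subsection{An oracle inequality}

\begin{theorem}\label{infinite}
Assume that the dictionary is normalized. Then $\fc_p$ converges almost surely
in $\HH$. Its limit satisfies
\[
\E\nm{f-\fc_\infty}^2\le L_\infty(f)+2\eps^2
\]
and, for all $z>0$, with probability at least $1-e^{-z}$,
\[
\nm{f-\fc_\infty}^2\le L_\infty(f)+2\eps^2(1+z).
\]
\end{theorem}

\begin{remark}
Let $L_p$ be the benchmark of Section \ref{s3} for $\{\phi_1,\dots,\phi_p\}$,
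and $\lambda_p=4\eps(\sqrt{\ln p}+1)$. Since $2\eps t_j\le\lambda_p$ for
$j\le p$, we have $L_\infty(f)\le\inf_pL_p(f,\lambda_p)$. So $\fc_\infty$ obeys
the bound on the quadratic risk given by \cite[Theorem 4.2]{MM}, with leading
constant one and without the term $\eps^2\ln p$. The rates over interpolation
spaces in \cite[Proposition 5.7]{MM} are deduced from that bound alone, so they
hold for $\fc_\infty$ as well.
\end{remark}

\section{Rates of convergence over $\ell_1$-balls}\label{s5}

We return to a dictionary of size $p$ and consider
$\mathcal B(R)=\{f\in E:\nl f\le R\}$. For $R<p\eps$, put
$t_*=\sqrt{2\ln(p\eps/R)}$.

\subsection{Upper bounds of the quadratic risk}

When the target lies in the span of the dictionary, the coefficient of the
$\ell_1$-norm can be halved once more.

\begin{proposition}\label{ball}
For a normalized dictionary, all $\lambda>0$ and all $f\in\mathcal B(R)$,
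\begin{equation}\label{ball1}
\left(\E\nm{f-\fc}^2\right)^{1/2}\le\sqrt{\lambda R/2}+\eps\sqrt{p\,\psi_0(\lambda/(2\eps))}.
\end{equation}
In particular, if $R<p\eps$ and $\lambda=2\eps t_*$, then
\begin{equation}\label{ball2}
\E\nm{f-\fc}^2\le R\,\eps\,t_*\left(1+1.3\,t_*^{-2}\right)^2 .
\end{equation}
\end{proposition}

The corresponding term in the bound of \cite{B17} for the constrained estimator
is $124\,R\eps\sqrt{\ln(2ep\eps/R)}$.

The choice $\lambda=2\eps t_*$ depends on $R$. This dependence can be removed at
no asymptotic cost in the regime
\begin{equation}\label{regime}
p\to\infty,\qquad\frac R{\eps\sqrt{\ln p}}\to\infty,\qquad\frac R{p\eps}\to0 .
\end{equation}
We split the observation by adding noise, as is done in aggregation \cite{Nem}.
Simulate an independent isonormal process $W'$ and, with $\nu=(\ln p)^{-1/4}$,
set
\[
Y_1=Y+\eps\nu W',\qquad Y_2=Y-\eps\nu^{-1}W'.
\]
These are independent observations of $f$ with noise levels
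$\eps_1=\eps\sqrt{1+\nu^2}$ and $\eps_2=\eps\sqrt{1+\nu^{-2}}$. For
$1\le k\le\lceil\log_2p\rceil$, let $\fc^{(k)}$ be the Lasso computed from $Y_1$
with $\lambda=2\eps_1\sqrt{2k\ln2}$. Let $\tilde f$ minimize
$-2Y_2(h)+\nm h^2$ among the $\fc^{(k)}$.

\begin{proposition}\label{adapt}
Under \eqref{regime}, uniformly over normalized dictionaries,
\[
\sup_{f\in\mathcal B(R)}\E\nm{f-\tilde f}^2\le(1+o(1))\,R\,\eps\,t_* .
\]
\end{proposition}

\subsection{Lower bound in the orthonormal case}

The next result is due to Donoho and Johnstone \cite{DJ}. A short proof is
recalled in Section \ref{s7}.

\begin{proposition}\label{lower}
If the dictionary is orthonormal, then under \eqref{regime} every estimator
$\bar f$ satisfies
$\sup_{f\in\mathcal B(R)}\E\nm{f-\bar f}^2\ge(1-o(1))R\,\eps\,t_*$.
\end{proposition}

Under \eqref{regime}, the largest minimax risk over all normalized dictionaries
is therefore equivalent to $R\eps\sqrt{2\ln(p\eps/R)}$. Orthonormal dictionaries
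are asymptotically least favorable, and both the Lasso and $\tilde f$ attain
this value.

\section{A Gaussian comparison theorem}\label{s6}

We now describe the tool behind the preceding upper bounds. Let $\xi$ be the
standard Gaussian vector of $E$ that represents $W$, and consider the polytope
\[
P=\{z\in E:|\ps{\phi_j}z|\le t\text{ for }j=1,\dots,p\}.
\]
When $f=0$ and $\lambda=2\eps t$, the loss $\nm\fc$ is equal to $\eps$ times the
distance $d(\xi,P)$. This distance is the noise barrier of Bellec \cite{B18},
and distances of this kind were used to bound the risk of proximal estimators by
Oymak and Hassibi \cite{OH}. The moment $\E\exp(d(\xi,P)^2/2)$ is the penalized
Shtarkov integral of the model, whose role in risk bounds is studied in
\cite{GM}. The difficulty is to bound these quantities when nothing is known
about the angles between the slabs that define $P$.

\begin{theorem}\label{gauss}
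Let $A_1,\dots,A_m$ be nonempty closed convex subsets of $\R^n$, symmetric about
the origin, and let $A$ be their intersection. Let $\xi$ be a standard Gaussian
vector in $\R^n$. Then
\begin{equation}\label{g0}
\E\,d(\xi,A)^2\le\sum_{j=1}^m\E\,d(\xi,A_j)^2
\end{equation}
and, for all $s<1$ with $s\ne0$,
\begin{equation}\label{gs}
\frac1s\ln\E\,e^{s\,d(\xi,A)^2/2}\le\sum_{j=1}^m\frac1s\ln\E\,e^{s\,d(\xi,A_j)^2/2}.
\end{equation}
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item As $s\to-\infty$, \eqref{gs} gives
$\PP(\xi\in A)\ge\prod_j\PP(\xi\in A_j)$. This is the Gaussian correlation
inequality of Royen \cite{Roy}, proved for slabs by \v Sid\'ak \cite{Sid}. Other
proofs and extensions are given in \cite{Mil,NT,MNT}. We do not use these
results. The Lasso requires the range $s\ge0$.
\item \v Sid\'ak's inequality and Talagrand's transport inequality \cite{Tal}
together give $\E\,d(\xi,P)^2\le-2p\ln\PP(|Z|\le t)$. For large $t$ this exceeds
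$p\,\psi_0(t)$ by a factor of order $t^2$. Such a loss would make the series in
the proof of Theorem \ref{infinite} diverge.
\item The proof follows a Legendre-type transform along the heat flow. This idea
has been used for the Blaschke--Santal\'o inequality, see \cite{CGNT}, and
comparison principles for convex envelopes of solutions go back at least to
\cite{ALL}. Equation \eqref{flow} below has the form of Wetterich's flow
equation \cite{Wet}. What we exploit is that its right-hand side is subadditive
on convex functions.
\end{enumerate}
\end{remark}

\section{Proofs}\label{s7}

We use Pr\'ekopa's theorem \cite{Pre}: if $g(x,y)$ is log-concave in $(x,y)$,
then $x\mapsto\int g(x,y)\,dy$ is log-concave. For a nonempty closed convex set
$A$, the function
\begin{equation}\label{Psi}
\Psi_A(y)=\max_{z\in A}\left(\ps zy-\tfrac12\nm z^2\right)=\tfrac12\nm y^2-\tfrac12d(y,A)^2
\end{equation}
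is convex, and it is even if $A$ is symmetric.

\subsection{Oracle inequalities}

\subsubsection{Proof of Theorem \ref{gauss}}

All the sets contain $0$, so all the distances are at most $\nm\xi$. Hence
\eqref{g0} follows from \eqref{gs} as $s\to0$. Fix $s<1$ with $s\ne0$, and
$K>0$. Put $k=K/(1+K)$, $d_j=d(\cdot,A_j)$, and $c_\tau=1-s\tau$, which is
positive for $0\le\tau\le1$. Define
\[
R_\tau V(y)=\frac1s\ln\E\exp\left(sV(y+\sqrt\tau\,\xi)\right).
\]
The operator $R_\tau$ preserves order. Moreover, $sR_\tau V$ is convex when $sV$
is convex, by H\"older's inequality, and concave when $sV$ is concave, by
Pr\'ekopa's theorem. So $R_\tau$ preserves both convexity and concavity. Below,
gradients and Hessians are taken in the space variable, and $\preceq$ is the
order on symmetric matrices.

\paragraph{Step 1: the heat flow.}
Let $G_j(\tau,\cdot)=R_\tau(kd_j^2/2)$ and $\rho=1-sk\tau>0$. Since
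$0\le d_j(y)\le\nm y$, the function $G_j$ is finite, nonnegative and smooth on
$(0,1]\times\R^n$. It is even in $y$ and tends pointwise to $kd_j^2/2$ as
$\tau\to0$. As $e^{sG_j}$ solves the heat equation,
\begin{equation}\label{heat}
\partial_\tau G_j=\tfrac12\tr\nabla^2G_j+\tfrac s2\nm{\nabla G_j}^2 .
\end{equation}
The function $G_j(\tau,\cdot)$ is convex because $d_j^2$ is. Using \eqref{Psi}
and completing the square in the Gaussian integral, we also find
\[
G_j(\tau,y)=\frac{k\nm y^2}{2\rho}-\frac n{2s}\ln\rho+R_{\tau/\rho}(-k\Psi_{A_j})(y/\rho),
\]
and the last term is concave in $y$. Therefore
\begin{equation}\label{hess}
0\preceq\nabla^2G_j\preceq\frac k\rho\,I,\qquad\text{where }\ \frac k\rho<\frac1{c_\tau}\ \text{ since }k<1 .
\end{equation}

\paragraph{Step 2: a change of unknown.}
For $0<\tau\le1$, set
\[
u_j(\tau,x)=\max_y\left(G_j(\tau,y)-\frac{\nm{y-x}^2}{2c_\tau}\right).
\]
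By \eqref{hess}, the function being maximized is strongly concave. Its maximizer
$y$ is the unique solution of $y-x=c_\tau\nabla G_j(\tau,y)$, and it is smooth
in $(\tau,x)$ by the implicit function theorem. With
$\Gamma=\nabla^2G_j(\tau,y)$, differentiation gives
\[
\nabla u_j(\tau,x)=\nabla G_j(\tau,y),\qquad
M_j:=\nabla^2u_j(\tau,x)=\Gamma(I-c_\tau\Gamma)^{-1}\succeq0,
\]
and hence $\Gamma=M_j(I+c_\tau M_j)^{-1}$. Since $\partial_\tau c_\tau=-s$, we
also have $\partial_\tau u_j=\partial_\tau G_j-\frac s2\nm{\nabla G_j}^2$. By
\eqref{heat},
\begin{equation}\label{flow}
\partial_\tau u_j=\tfrac12\tr\left[M_j(I+c_\tau M_j)^{-1}\right].
\end{equation}

We need two values of $u_j$. First, an even concave function is maximal at the
origin, so
\begin{equation}\label{origin}
u_j(1,0)=G_j(1,0)\le R_1(d_j^2/2)(0).
\end{equation}
Secondly, \eqref{flow} shows that $u_j$ is nondecreasing in $\tau$. Letting
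$\tau\to0$ in its definition, we get
$u_j(\tau,x)\ge\frac k2d_j(y)^2-\frac12\nm{y-x}^2$ for all $\tau$ and $y$. Take
$y=x+K(x-x')$, where $x'$ is the projection of $x$ onto $A_j$. Then
$d_j(y)=(1+K)d_j(x)$, and so
\begin{equation}\label{init}
u_j(\tau,x)\ge\tfrac K2\,d_j(x)^2 .
\end{equation}

\paragraph{Step 3: the sum gives a supersolution.}
Let $w=\sum_ju_j$, which is smooth, nonnegative and convex in $x$, and set
\[
F(\tau,y)=\min_x\left(w(\tau,x)+\frac{\nm{y-x}^2}{2c_\tau}\right)\ge0 .
\]
The minimizer $x$ solves $x+c_\tau\nabla w(\tau,x)=y$ and is smooth in
$(\tau,y)$. With $M=\sum_jM_j$ evaluated at $(\tau,x)$, differentiation gives
\[
\nabla F=\nabla w,\qquad\nabla^2F=M(I+c_\tau M)^{-1},\qquad
\partial_\tau F=\partial_\tau w+\tfrac s2\nm{\nabla F}^2 .
\]
Now $0\preceq M_j\preceq M$, so $(I+c_\tau M)^{-1}\preceq(I+c_\tau M_j)^{-1}$.
Together with \eqref{flow}, this yields
\[
\tr\nabla^2F=\sum_j\tr\left[M_j(I+c_\tau M)^{-1}\right]
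\le\sum_j\tr\left[M_j(I+c_\tau M_j)^{-1}\right]=2\,\partial_\tau w .
\]
We conclude that
\begin{equation}\label{super}
\partial_\tau F\ge\tfrac12\tr\nabla^2F+\tfrac s2\nm{\nabla F}^2 .
\end{equation}

\paragraph{Step 4: comparison.}
Let $X$ be a standard Brownian motion in $\R^n$ started at $0$, and let
$0<\delta<1$. Apply It\^o's formula and \eqref{super} to $\exp(sF(1-r,X_r))$ for
$0\le r\le1-\delta$. If $s>0$, this process is a nonnegative local
supermartingale, hence a supermartingale. If $s<0$, it is a local submartingale
with values in $[0,1]$, hence a submartingale. In both cases,
\begin{equation}\label{ito}
\frac1s\ln\E\exp\left(sF(\delta,X_{1-\delta})\right)\le F(1,0)\le w(1,0).
\end{equation}
Consider the continuous function
\[
V_K(y)=\min_x\Big(\frac K2\sum_jd_j(x)^2+\frac12\nm{y-x}^2\Big).
\]
By \eqref{init}, $F(\delta,\cdot)\ge\min(1,c_\delta^{-1})\,V_K$. Insert this in
\eqref{ito} and let $\delta\to0$, using Fatou's lemma if $s>0$ and bounded
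convergence if $s<0$. With \eqref{origin}, we obtain
\[
R_1V_K(0)\le\sum_jR_1(d_j^2/2)(0).
\]
Finally, let $K\to\infty$. A minimizer $x_K$ for $V_K(y)$ satisfies
$\nm{y-x_K}\le\nm y$ and $\sum_jd_j(x_K)^2\le\nm y^2/K$, so its cluster points
lie in $A$. Hence $V_K(y)$ increases to $d(y,A)^2/2$, and \eqref{gs} follows by
monotone convergence. \hfill$\Box$

\subsubsection{Proof of Theorem \ref{main}}

We allow unequal weights, for use in the proof of Theorem \ref{infinite}. Let
$t_1,\dots,t_p>0$ and $b\ge1$. Put
$N(h)=\inf\{\sum_jt_j|\theta_j|:h=\theta.\phi\}$, and let $\fc$ minimize
$\gamma+2\eps bN$ over $E$. For $h\in E$, set
\[
\Delta_h=\nm{f-\fc}^2+2\eps(b-1)N(\fc)-\nm{f-h}^2-2\eps bN(h).
\]
We claim that, for $0<s\le1$,
\begin{equation}\label{weighted}
\E\exp\left(\frac{s\Delta_h}{2\eps^2}\right)\le\exp\Big(\frac s2\sum_j\psi_s(t_j)\Big),
\qquad\E\Delta_h\le\eps^2\sum_j\psi_0(t_j).
\end{equation}
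Taking $t_j=\mu/(2\eps)$, $b=\lambda/\mu$ and $h$ optimal for $L(f,\lambda)$
gives \eqref{exp} and \eqref{mean}. Markov's inequality with $s=1$ then gives
\eqref{dev}.

Dividing $f$, $h$ and $\fc$ by $\eps$, we may assume that $\eps=1$. Identify $E$
with $\R^n$ and write $W(h)=\ps\xi h$ on $E$. The criterion minus $\nm\cdot^2$
is convex, so the criterion at $h$ exceeds its minimum by at least
$\nm{\fc-h}^2$. This standard observation (see \cite{KLT,BLT}) reads
\begin{equation}\label{basic}
\nm{f-\fc}^2+2bN(\fc)\le\nm{f-h}^2+2bN(h)+2\ps\xi{\fc-h}-\nm{\fc-h}^2 .
\end{equation}
Let $A_j=\{z\in E:|\ps{\phi_j}z|\le t_j\}$ and $P=\bigcap_jA_j$. For $z\in P$ we
have $\ps z\fc\le N(\fc)$, and therefore
\begin{equation}\label{split}
\ps\xi{\fc-h}\le N(\fc)-\ps zh+\nm{\xi-z}\,\nm{\fc-h}.
\end{equation}
Combining \eqref{basic} and \eqref{split}, we get
\begin{equation}\label{path}
\Delta_h\le\nm{\xi-z}^2-2\ps zh\qquad\text{for all }z\in P .
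\end{equation}
Minimizing over $z$ and using \eqref{Psi},
\begin{equation}\label{path2}
\Delta_h\le\nm\xi^2-2\Psi_P(\xi+h)=d(\xi+h,P)^2-2\ps\xi h-\nm h^2 .
\end{equation}
For $0<s<1$, it follows that $\E e^{s\Delta_h/2}\le I(h)$, where
\[
I(h)=(2\pi)^{-n/2}\int\exp\left(-\frac{1-s}2\nm y^2-s\Psi_P(y+h)\right)dy .
\]
The function $I$ is even, and it is log-concave by Pr\'ekopa's theorem. Hence
$I(h)\le I(0)=\E\exp(s\,d(\xi,P)^2/2)$.

If $\phi_j\ne0$, then $d(\xi,A_j)$ has the law of $(|Z|-t_j/\nm{\phi_j})_+$,
which is at most $(|Z|-t_j)_+$. If $\phi_j=0$, this distance vanishes. Theorem
\ref{gauss} now gives the first bound in \eqref{weighted} for $s<1$, and Fatou's
lemma extends it to $s=1$. By Jensen's inequality,
$\E\Delta_h\le\sum_j\psi_s(t_j)$, and the second bound follows as $s\to0$.
\hfill$\Box$

\subsubsection{Proof of Proposition \ref{sparse}}

Take $\eps=1$, $b=1$ and $t_j=t=\lambda/2$ above, and assume that
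$B=B(S,\eta)$ is finite. For $j\in S$, choose $\sigma_j=\pm1$ with
$\sigma_j\theta_j=|\theta_j|$. The function
\[
q(h)=t\,\sup\Big\{\sum_{j\in S}\sigma_j\delta_j-\eta\nm{\delta_{S^c}}_1:\ \delta.\phi=h\Big\}
\]
is concave and positively homogeneous on $E$, and $q(h)\le tB\nm h$. By the
Hahn--Banach theorem, there is $x\in E$ with $q(h)\le\ps xh\le tB\nm h$ for all
$h\in E$. Thus $\nm x\le tB$. Testing with $h=\pm\phi_j$ shows that
$\ps x{\phi_j}=t\sigma_j$ for $j\in S$ and $|\ps x{\phi_j}|\le\eta t$ for
$j\notin S$.

Let $P'$ be the set of $z\in E$ such that $\ps{\phi_j}z=0$ for $j\in S$ and
$|\ps{\phi_j}z|\le(1-\eta)t$ for $j\notin S$. Then $x+P'\subset P$. The
projection $z'$ of $\xi$ onto $P'$ is centered, by symmetry. Apply \eqref{path}
with $z=x+z'$ and $h=\theta.\phi$, and take expectations:
\[
\E\nm{f-\fc}^2\le\nm{f-h}^2+2t\nm\theta_1-2\ps xh+\nm x^2+\E\,d(\xi,P')^2 .
\]
Here $2t\nm\theta_1-2\ps xh\le2t(1+\eta)\nm{\theta_{S^c}}_1$. By \eqref{g0} and
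$\psi_0(0)=1$, the last term is at most $|S|+(p-|S|)\psi_0((1-\eta)t)$.
\hfill$\Box$

\subsubsection{Proof of Theorem \ref{infinite}}

By \eqref{psi} and comparison with an integral,
\[
\sum_{j\ge1}\psi_1(t_j)\le\frac1{\sqrt\pi}\sum_{k\ge2}\frac1{k(\ln k)^{3/2}}
\le\frac1{\sqrt\pi}\left(\frac1{2(\ln2)^{3/2}}+\frac2{\sqrt{\ln2}}\right)<2 .
\]
So \eqref{weighted}, with $b=1$ and $h=0$, shows that $\E\nm{\fc_p}^2$ is
bounded in $p$.

The criterion along the ray $\{a\fc_p:a>0\}$ is minimal at $a=1$. It follows
that the minimum of the criterion of order $p$ is $-\nm{\fc_p}^2$. For $p<p'$,
the vector $\fc_p$ is admissible at order $p'$, and strong convexity gives
\[
\nm{\fc_{p'}-\fc_p}^2\le\nm{\fc_{p'}}^2-\nm{\fc_p}^2 .
\]
Thus $\nm{\fc_p}^2$ is nondecreasing and has a finite limit almost surely, and
$(\fc_p)$ is almost surely a Cauchy sequence.

Now fix a finitely supported $\theta$, apply \eqref{weighted} to
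$h=\theta.\phi$, and let $p\to\infty$ using Fatou's lemma. After taking the
infimum over $\theta$, we obtain
\[
\E\exp\left(\frac{\nm{f-\fc_\infty}^2-L_\infty(f)}{2\eps^2}\right)\le e .
\]
Jensen's and Markov's inequalities give the two assertions. \hfill$\Box$

\subsection{Optimality}

In this subsection we take $\eps=1$, by scaling. Let $e_0,e_1,\dots$ be
orthonormal and $Z_j=W(e_j)$.

\subsubsection{Proof of Proposition \ref{sharp}}

(i) Here $L(0,\lambda)=0$ and the Lasso is soft-thresholding at $t=\lambda/2$.
So $\Delta$ is a sum of $p$ independent copies of $(|Z|-t)_+^2$.

\smallskip\noindent
(ii) For the approximation term, take $f$ orthogonal to $E$ and let
$\nm f\to\infty$. The risk is at least $\nm f^2$, while the modified benchmark
is at most $a\nm f^2$.

For the $\ell_1$-term, take all the $\phi_j$ equal to $\alpha e_0$ with
$0<\alpha\le1$, and $f=\tau e_0$ with $\tau=\lambda/(2\alpha)$. The Lasso
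soft-thresholds $\tau+Z_0$ at level $\tau$. So $\nm\fc\le|Z_0|$ and the risk is
at least $\tau^2-2\tau$. The choice $h=(1-a)f$ shows that the modified benchmark
is at most $(1-(1-a)^2)\tau^2$. The difference tends to infinity as
$\alpha\to0$.

\smallskip\noindent
(iii) Let $x=(\lambda-\mu)/2$, $\phi_j=\alpha e_0+\sqrt{1-\alpha^2}\,e_j$ for
$1\le j\le p$, and $f=(x/\alpha)e_0$, where $0<\alpha<1$. The dictionary is
linearly independent. Writing $\fc=\tc.\phi$ and using
$L(f,\lambda)\le\nm f^2$, we have
\[
\Delta\ge\nm\fc^2-2x\sum_j\tc_j+2x\nm\tc_1\ge(1-\alpha^2)\sum_j\tc_j^2 .
\]
As $\alpha\to0$, the Lasso criterion converges almost surely, locally uniformly
in $\theta$, to
\[
\sum_j\left(\theta_j^2-2(x+Z_j)\theta_j+\lambda|\theta_j|\right).
\]
By convexity, $\tc$ converges to the unique minimizer of this limit, whose
coordinates have positive parts $(Z_j-\mu/2)_+$. Fatou's lemma gives
$\liminf\E\Delta\ge p\,\E(Z-\mu/2)_+^2=\frac12p\,\psi_0(\mu/2)$. \hfill$\Box$

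\subsubsection{Proof of Theorem \ref{const}}

\paragraph{Upper bounds.}
Let $0<a<1$ be such that $a\lambda\ge2\sqrt{2\ln p}$, and assume that
$\lambda\ge1$. By \eqref{psi}, $p\,\psi_0(a\lambda/2)\le1\le\lambda$. So
\eqref{mean} with $\mu=a\lambda$ gives
\[
(1-a)\,\E\left[\nm{f-\fc}^2+\lambda\nl\fc\right]\le L(f,\lambda)+\lambda ,
\]
that is, $C^*\le1/(1-a)$. The choice $a=2\sqrt{2\ln p}/\lambda$ yields
$\limsup C^*\le1/(1-\kappa)$ when $\kappa<1$. If $\lambda\ge4(\sqrt{\ln p}+1)$,
we may take $a=1/\sqrt2$, and then $C^*\le2+\sqrt2$.

\paragraph{Lower bound.}
Put $t=\lambda/2$, so that $t\sim\sqrt{2\ln p}/\kappa$. Fix $c,\beta\in(0,1)$
with $1-c<\kappa\beta$, and let $\alpha=\sqrt{1-\beta^2}$. Consider
\[
\phi_1=\alpha e_1,\qquad\phi_j=c\alpha e_1+\beta e_j\quad(2\le j\le p),\qquad f=t^2\phi_1 .
\]
This dictionary is normalized and linearly independent, and
$L(f,\lambda)\le\lambda t^2$. Write $\fc=\tc.\phi$ and
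$r_j=Y(\phi_j)-\ps\fc{\phi_j}$. The optimality conditions state that
$|r_j|\le t$, and that $r_j=t$ if $\tc_j>0$. With
$T=\tc_1+c\sum_{j\ge2}\tc_j$, we compute
\[
r_1=\alpha^2(t^2-T)+\alpha Z_1,\qquad r_j=c\,r_1+\beta Z_j-\beta^2\tc_j\quad(j\ge2).
\]
If $\tc_1\le0$, the inequality $r_1\le t$ gives
\[
c\nm\tc_1\ge T\ge t^2-(t+|Z_1|)/\alpha^2 .
\]
If $\tc_1>0$, then $r_1=t$, and $r_j\le t$ gives
$\beta^2\tc_j\ge\beta Z_j-(1-c)t$. In this case $\nm\tc_1$ is at least the
number of $j\ge2$ such that $\beta Z_j\ge(1-c)t+1$. That number is binomial with
mean $p^{1-\varrho^2+o(1)}$, where $\varrho=(1-c)/(\kappa\beta)<1$. Since
$t^2=O(\ln p)$, it exceeds $t^2/c$ with probability tending to one.

The two cases together show that $\E\nl\fc\ge(1-o(1))\,t^2/c$. Therefore
\[
C^*\ge\frac{\lambda\,\E\nl\fc}{\lambda t^2+\lambda}\ge\frac{1-o(1)}c .
\]
Every $c\in(0,1)$ with $c>1-\kappa$ is admissible for some $\beta$, which proves
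the stated limit. Finally, $\lambda=4(\sqrt{\ln p}+1)$ corresponds to
$\kappa=1/\sqrt2$, so $2+\sqrt2$ cannot be lowered. \hfill$\Box$

\subsection{Rates of convergence}

We again take $\eps=1$.

\subsubsection{Proofs of the upper bounds}

\paragraph{Proof of Proposition \ref{ball}.}
Apply \eqref{basic} and \eqref{split} with $b=1$, $t_j=\lambda/2$ and $h=f$,
taking for $z$ the projection of $\xi$ onto $P$. This gives
\[
\nm{f-\fc}^2\le\lambda R/2-\ps zf+d(\xi,P)\,\nm{f-\fc}.
\]
The vector $z$ is centered. Put $v=(\E\nm{f-\fc}^2)^{1/2}$, which is finite by
\eqref{mean}. The Cauchy--Schwarz inequality and \eqref{g0} yield
$v^2\le\lambda R/2+v\sqrt{p\,\psi_0(\lambda/2)}$, and \eqref{ball1} follows. For
\eqref{ball2}, note that $p\,\psi_0(t_*)\le\sqrt{8/\pi}\,R\,t_*^{-3}$ by
\eqref{psi}, and that $(8/\pi)^{1/4}<1.3$. \hfill$\Box$

\paragraph{Proof of Proposition \ref{adapt}.}
Let $m=\lceil\log_2p\rceil$ and $k=\lceil\log_2(p/R)\rceil$. For large $p$ we
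have $1\le k\le m$. Since $\eps_1\to1$, $t_*\to\infty$ and $p2^{-k}\le R$,
inequalities \eqref{ball1} and \eqref{psi} give
\[
\E\nm{f-\fc^{(k)}}^2\le(1+o(1))Rt_* .
\]
Write $Y_2=\ps f\cdot+\eps_2W_2$, and let $T$ be the maximum over $l\le m$ of
\[
|W_2(\fc^{(l)}-\fc^{(k)})|\big/\nm{\fc^{(l)}-\fc^{(k)}},
\]
with $0/0=0$. Given $Y_1$, each ratio is zero or has the law of $|Z|$. As
$\E e^{Z^2/4}=\sqrt2$, Jensen's inequality gives $\E T^2\le4\ln(2m)$. By the
definition of $\tilde f$,
\[
\nm{f-\tilde f}^2\le\nm{f-\fc^{(k)}}^2+2\eps_2T\left(\nm{f-\tilde f}+\nm{f-\fc^{(k)}}\right),
\]
and hence $\nm{f-\tilde f}\le\nm{f-\fc^{(k)}}+2\eps_2T$.

It remains to see that $\eps_2^2\,\E T^2=O(\sqrt{\ln p}\,\ln\ln p)$ is
negligible. If $R\le\sqrt p$, then $t_*\ge\sqrt{\ln p}$, and \eqref{regime}
gives $Rt_*\ge\ln p$ for large $p$. The same bound is clear if $R>\sqrt p$. The
triangle inequality in $L^2$ completes the proof. \hfill$\Box$

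\subsubsection{Proof of the lower bound in the orthonormal case}

\paragraph{Proof of Proposition \ref{lower}.}
Fix $\delta\in(0,1)$. Put $a=(1-\delta)t_*$, $k=\lfloor R/a\rfloor$ and
$m=\lfloor p/k\rfloor$. Under \eqref{regime}, $k\to\infty$, and $m\ge p/R$ for
large $p$. Form $k$ disjoint blocks of $m$ coordinates. Independently in each
block, give the value $a$ to one uniformly chosen coordinate, and set all other
coordinates to zero. This prior is supported by $\mathcal B(R)$.

Consider one block, with chosen coordinate $J$, and let $Z_j=W(\phi_j)$. The
posterior probability of $J$ is
\[
\pi=\frac{e^{aY(\phi_J)}}{\sum_je^{aY(\phi_j)}}\le\exp\Big(a\big(a+Z_J-\max_{j\ne J}Z_j\big)\Big).
\]
Since $\sqrt{2\ln m}\ge t_*$, the maximum exceeds $(1-\delta/2)t_*$ with
probability tending to one. So $\pi\to0$ in probability. The posterior mean
makes the error $a(1-\pi)$ on coordinate $J$. The Bayes risk is therefore at
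least $ka^2\,\E(1-\pi)^2=(1-o(1))(1-\delta)Rt_*$, and $\delta$ is arbitrary.
\hfill$\Box$

\end{document}
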